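\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cp}{\mathbf{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\norm}[2][{}]{\|#2\|_{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\title[Invariant currents without stability]{Invariant Currents for Meromorphic Maps without $1$-Stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
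\subjclass[2020]{37F80, 32H50, 32U40, 14E05}
\keywords{complex dynamics, meromorphic maps, Green currents, equidistribution, valuations}

\begin{document}

\begin{abstract}
We consider a meromorphic self-map of a compact K\"ahler manifold whose dynamical degrees satisfy $\lambda_2<\lambda_1^2$. With no stability assumption, we prove that the normalized pullbacks of a K\"ahler form converge to a canonical current. So do the pullbacks of any positive closed $(1,1)$ current whose generic Lelong numbers vanish along finitely many subvarieties. On surfaces this condition is also necessary, the convergence is exponentially fast for forms and curves, and the limit charges no curve. For surface maps with $\lambda_2<\lambda_1$ we also prove that normalized pushforwards converge. Neither inequality on the degrees can be relaxed.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f:X\dashrightarrow X$ be a dominating meromorphic map of a compact connected K\"ahler manifold $(X,\om)$ of dimension $k\ge2$. Its dynamical degrees
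$$
\lambda_j=\lim_{n\to\infty}\Big(\int (f^n)^*\om^j\wedge\om^{k-j}\Big)^{1/n}
$$
are bimeromorphic invariants and form a log-concave sequence \cite{DS1}. In particular $\lambda_2\le\lambda_1^2$. A surface map has \emph{small topological degree} if $\lambda_2<\lambda_1$. The ergodic study of $f$ usually starts from a limit of the currents $\lambda_1^{-n}(f^n)^*\om$, and the classical constructions of this limit require $f$ to be \emph{$1$-stable}, meaning that $(f^n)^*=(f^*)^n$ on $H^{1,1}(X)$. See \cite{Sib} for projective space and \cite{G,Bay} for other manifolds.

For $1$-stable surface maps of small topological degree, Diller, Dujardin and Guedj \cite[Theorems 2 and 3]{DDG} proved that the normalized pullbacks and pushforwards of a K\"ahler form converge to currents $T^+$ and $T^-$, which are respectively laminar and woven when $X$ is projective. Their program begins by making $f$ $1$-stable on a suitable model. This cannot always be done. Favre \cite{Fav} found monomial counterexamples, and Bell, Diller and Jonsson \cite{BDJ} found maps of small topological degree for which $\lambda_1$ is transcendental.

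In cohomology the difficulty has been overcome by working on all blowups of $X$ at once \cite{BFJ,DaF}. Much less is known for currents. Diller and Roeder \cite{DR} constructed $T^\pm$ for a class of toric surface maps with no stable model. Nerri\`ere \cite{Ne} treated generic random products of Cremona maps. He also showed that, for a plane map of small topological degree, convergence would follow if no cluster value charged a curve on any model, and he asked whether this is so \cite[Question 1.2]{Ne}. As he points out, the existence of $T^+$ for unstable maps has remained open. Here we prove it in every dimension, as soon as $\lambda_2<\lambda_1^2$.

\medskip
\begin{center}$\diamond$\end{center}
\medskip

We now state the results. Section \ref{sec:coh} sets up the action of $f$ on classes and currents over all blowups, and Section \ref{sec:T+} proves the following.

\begin{theo}\label{main1}
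Let $f$ be a dominating meromorphic self-map of a compact K\"ahler manifold $X$ with $\lambda_2<\lambda_1^2$. There are a non-zero positive closed $(1,1)$ current $T^+$ and finitely many (possibly no) irreducible subvarieties $Z_1,\dots,Z_r\subsetneq X$ such that
$$
\lim_{n\to\infty}\lambda_1^{-n}(f^n)^*S=cT^+
$$
for every positive closed $(1,1)$ current $S$ whose generic Lelong number along each $Z_i$ is zero. The constant $c$ depends only on the class of $S$, and is positive if $S$ is a K\"ahler form.

The current $f^*T^+-\lambda_1T^+$ is an effective divisor carried by the hypersurfaces that $f$ contracts. It vanishes if $f$ is $1$-stable.
\end{theo}

On the tower of all blowups, $T^+$ is exactly invariant and has minimal singularities among the invariant currents in its class (Theorem \ref{thm:construct}). Holomorphic maps of $\cp^k$, whose exceptional sets were studied in \cite{FJ1,DS2}, satisfy $\lambda_2=\lambda_1^2$ and so lie in the complementary range.

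The convergence comes from an alternative for the least singular current in the invariant class. If this current charges no divisor, its pullbacks converge by monotonicity, and a volume estimate shows that pullbacks of K\"ahler forms follow them. If it charges a divisor, then the class contains only one current with an infinite backward orbit, and convergence follows from compactness. We never need to know which case occurs. The $Z_i$ are the centers of finitely many periodic valuations, akin to the eigenvaluations of Favre and Jonsson \cite{FJ2}. In Section \ref{sec:surf} we study the dynamics near these valuations when $k=2$.

\begin{theo}\label{main2}
In the setting of Theorem \ref{main1}, suppose that $X$ is a surface.
\begin{enumerate}
\item There is $p\ge1$ such that $\lambda_1^{-pn}(f^{pn})^*S$ converges for every positive closed $(1,1)$ current $S$. The limit is a multiple of $T^+$ if and only if the generic Lelong number of $S$ along each $Z_i$ is zero.
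\item If $S$ is a smooth closed $(1,1)$ form, or a curve containing none of the $Z_i$, then $\lambda_1^{-n}(f^n)^*S$ converges exponentially fast against $C^2$ test forms.
\item $T^+$ charges no curve, on $X$ or on any blowup of $X$.
\item If $X$ is projective and $\lambda_2<\lambda_1$, then $T^+$ is a strongly approximable laminar current.
\end{enumerate}
\end{theo}

Item (3) answers Nerri\`ere's question. The alternative above applies equally to pushforwards, which are the subject of Section \ref{sec:T-}.

\begin{theo}\label{main3}
Let $f$ be a dominating meromorphic self-map of a compact K\"ahler surface with $\lambda_2<\lambda_1$. There is a non-zero positive closed $(1,1)$ current $T^-$ such that
$$
\lim_{n\to\infty}\lambda_1^{-n}(f^n)_*S=cT^-
$$
for every positive closed $(1,1)$ current $S$ without Lelong numbers, with $c>0$ if $S$ is a K\"ahler form. The current $f_*T^--\lambda_1T^-$ is an effective divisor carried by the image of the indeterminacy set, and it vanishes if $f$ is $1$-stable. If $X$ is projective, $T^-$ is a strongly approximable woven current.
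\end{theo}

The examples in Section \ref{sec:ex} show that Theorem \ref{main1} fails for $\lambda_2=\lambda_1^2$ and that Theorem \ref{main3} fails for $\lambda_2=\lambda_1$, even after passing to an iterate. Some questions are left open. We do not prove Theorem \ref{main2} in higher dimension, nor the analogues of (1)--(3) for $T^-$. As in \cite{DDG}, the geometric structure of $T^\pm$ is obtained only for projective $X$.

\section{Cohomology and currents on all blowups}\label{sec:coh}

We scale $\om$ so that $dV=\om^k$ has mass one, and normalize $dd^c$ by $dd^c\log|z|=[z=0]$. A \emph{current} is a difference of positive closed $(1,1)$ currents, and a \emph{dsh} function is a difference of quasiplurisubharmonic (qpsh) functions on $X$. We refer to \cite{Dem} for the theorems of Siu, Skoda and Ohsawa--Takegoshi. We write $\lambda=\lambda_1$ and assume throughout that $\lambda_2<\lambda^2$. In particular $\lambda>1$.

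\subsection{Weil currents}
The formalism is that of \cite{BFJ} for classes and of \cite{DR,Ne} for currents. A \emph{model} is a finite composition $\pi:Y\to X$ of blowups with smooth centers. A \emph{Weil current} is a family $S=(S_Y)$ of currents on all models, compatible with pushforward. It is \emph{positive} if every $S_Y$ is. Weil classes $\alpha=(\alpha_Y)$, with $\alpha_Y\in H^{1,1}_\R(Y)$, are defined in the same way, and $[S]$ is the class of $S$. Convergence means convergence on each model. A current, class or real divisor on one model defines a Weil object by pullback to higher models. Such objects are called \emph{Cartier}, and $\Div$ is the space of Cartier divisors.

The kernel of $\pi_*$, on currents as on classes, is the space of exceptional divisors. Hence $S$ is determined by $S_X$ and $[S]$. If $[S]$ is pulled back from $X$ then so is $S$, and if $[S]=0$ then $S=dd^cu$ with $u$ dsh. Moreover, a sequence of positive Weil currents whose classes converge has a convergent subsequence, and it converges as soon as it does so on $X$.

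For a prime divisor $E$ on a model $Y$, let $A(E)=1+\ord_EK_{Y/X}$ be its log discrepancy, and let $\ord_ES$ be its coefficient in the Siu decomposition of $S_Y$. Put
$$
\norm[A]{S}=\sup_E\frac{|\ord_ES|}{A(E)},\qquad \norm[*]{S}=\sup\{|\langle S_X,\phi\rangle|:\norm[C^2]{\phi}\le1\}.
$$
For a dsh function we set $\ord_Eu=\ord_Edd^cu$ and $\norm[A]{u}=\norm[A]{dd^cu}$. We call $S$ \emph{diffuse} if $\norm[A]{S}=0$. Every positive Weil current is the sum of a positive diffuse one and of its \emph{divisorial part}. By Skoda's theorem, a positive current $S$ on $X$ satisfies $\norm[A]{S}\le\max_x\nu(S,x)$, which is at most a constant times its mass.

Write $\alpha\ge0$ if every $\alpha_Y$ is pseudoeffective, and put
$$
|\alpha|=\inf\{t\ge0:-t\om\le\alpha\le t\om\}.
$$
This is a complete norm on the space where it is finite. That space contains the Cartier classes, since $\om$ is big on every model. Let $\cC(\alpha)$ be the set of positive Weil currents in the class $\alpha$.

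\begin{lem}\label{lem:min}
If $\alpha\ge0$, then $\cC(\alpha)$ is non-empty, convex and compact. It contains a current $S_{\min}$ such that every $S\in\cC(\alpha)$ equals $S_{\min}+dd^cu$ with $u\le0$. Moreover $\norm[*]{S}+\norm[A]{S}\le C|\alpha|$, where $C$ depends only on $(X,\om)$.
\end{lem}

\begin{proof}
Write $\alpha_Y=\pi^*\alpha_X-\sum c_EE$ with $E$ exceptional, and let $\beta$ be a smooth form in $\alpha_X$. The elements of $\cC(\alpha)$ correspond to the currents $\beta+dd^cu\ge0$ on $X$ with $\ord_Eu\ge c_E$ for all exceptional $E$. Imposing this only for $E\subset Y$ gives a set which is compact by semicontinuity of Lelong numbers, and non-empty because $\alpha_Y$ is pseudoeffective. These sets decrease with $Y$, which proves the first claim. The admissible $u\le0$ are stable under maxima, so by Choquet's lemma their regularized upper envelope is admissible. It defines $S_{\min}$. Finally, if $t>|\alpha|$ and $S'\in\cC(t\om-\alpha)$, then $S+S'$ is pulled back from a positive current of mass $t$ on $X$.
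\end{proof}

A \emph{Green function} of $P\in\Div$ is a function $G_P$ such that $dd^cG_P+P$ is a smooth form on some model. It is dsh and unique up to a bounded function. It is bounded below if $P\ge0$.

\begin{lem}\label{lem:approx}
Let $u$ be dsh. There are $P_m\in\Div$ with $\norm[A]{u+G_{P_m}}\to0$. If $u$ is qpsh, one can take for $mP_m$ the divisor of the multiplier ideal $\cJ(mu)$. Furthermore $\int e^{2|u|/t}dV<\infty$ for all $t>\norm[A]{u}$.
\end{lem}

\begin{proof}
Let $\tau(u)$ be the infimum of the $t$ for which the integral is finite. This is a seminorm by H\"older's inequality. Computing on a model where $P$ and $K_{Y/X}$ have normal crossings gives $\tau(G_P)\le\norm[A]{P}$.

Suppose $u$ is qpsh and let $w=u+G_{P_m}$, with $P_m$ as stated. By Ohsawa--Takegoshi, $w$ is bounded above, hence qpsh on a log resolution of $\cJ(mu)$. By the definition of $\cJ(mu)$, the function $e^{-2mw}$ is integrable. Thus $\tau(w)\le1/m$. Integrability near a general point of each $E$ gives $\norm[A]{w}\le1/m$. For $u$ dsh we take differences and obtain $\tau(u)\le\tau(G_{P_m})+2/m\le\norm[A]{u}+4/m$.
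\end{proof}

\subsection{Action on classes and currents}\label{ss:action}
Given a model $Y$, flattening \cite{Hi} provides a model $Y'$ such that the induced map $f:Y\dashrightarrow Y'$ contracts no hypersurface. We define $(f^*S)_Y$ as the usual pullback of $S_{Y'}$ by this map, and do likewise for classes. The result does not depend on $Y'$, and $(f^n)^*=(f^*)^n$ holds on Weil objects. If $S$ is a current on $X$, then $(f^{n*}S)_X$ is its usual pullback by $f^n$. The operator $f^*$ preserves positivity, Cartier objects and divisorial parts. It is continuous on positive currents, and $f^*dd^cu=dd^c(u\circ f)$.

Define $|Jf|$ by $f^*dV=|Jf|^2dV$. Then $G_J=-\log|Jf|$ is a Green function of a divisor $J\in\Div$. Each prime divisor $E$ is mapped onto a prime divisor $E'$ of some model, with some ramification index $e$. Computing at a general point of $E$ gives
\begin{equation}\label{eq:jac}
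\ord_Ef^*S=e\ord_{E'}S,\qquad eA(E')=A(E)+\ord_EJ.
\end{equation}
We put $L=\lambda^{-1}f^*$, acting on currents, classes and functions. It multiplies constant functions by $\kappa=\lambda^{-1}<1$.

\subsection{Spectral analysis}
Convergence of classes is due to \cite{BFJ} for surfaces and to \cite{DaF} for projective varieties, and the resulting degree asymptotics are extended to K\"ahler manifolds in \cite{Hu}. We need it for the norm $|\cdot|$, and we give a short proof using Siu's inequality in the manner of Xie \cite{Xie}.

\begin{prop}\label{prop:spec}
There are a Weil class $\alpha^+\ge0$ with $L\alpha^+=\alpha^+$ and $\alpha^+_X\ne0$, a linear form $\ell$ on Cartier classes which is positive on K\"ahler classes, and $\delta<1$, such that the following hold.
\begin{enumerate}
\item $|L^n\alpha-\ell(\alpha)\alpha^+|=O(\delta^n)$ for Cartier $\alpha$, and $|L^n\alpha|\le C|\alpha|$ for all $\alpha$.
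\item If $\alpha=L\alpha\le\alpha^+$ is a limit of classes of diffuse positive Weil currents, then $\alpha\in\R\alpha^+$.
\end{enumerate}
\end{prop}

\begin{proof}
By Popovici's form of Siu's inequality \cite{Po}, if $\beta$ is nef and big and $\alpha$ is nef on a compact K\"ahler $k$-fold, then
\begin{equation}\label{eq:siu}
\alpha\le k\,\frac{\beta^{k-1}\cdot\alpha}{\beta^k}\,\beta .
\end{equation}
For a nef and big Cartier class $\gamma$, put $d_n(\gamma)=f^{n*}\gamma\cdot\om^{k-1}$ and $\gamma_n=f^{n*}\gamma/d_n(\gamma)$. Then $d_n(\gamma)^{1/n}\to\lambda$, and $|\gamma_n|\le k$ by \eqref{eq:siu}. Fix $\delta<1$ with $\delta^2>\lambda_2/\lambda^2$. Log-concavity gives $\lambda_{j+1}/\lambda^{j+1}\le(\lambda_2/\lambda^2)^j$. Since dynamical degrees can be computed on any model, for nef and big Cartier classes $\gamma,\gamma',h$ we get
\begin{equation}\label{eq:mixed}
\gamma_n^j\cdot\gamma'_n\cdot h^{k-1-j}=O(\delta^{2jn}),\qquad1\le j\le k-1.
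\end{equation}
Let $\eps=\delta^n$ and $\beta=\gamma_n+\eps\om$. Then $\beta^k\ge k\eps^{k-1}$ and $\beta^{k-1}\cdot\gamma'_n\le\eps^{k-1}(1+C\eps)$. So \eqref{eq:siu} yields $\gamma'_n\le(1+C\eps)(\gamma_n+\eps\om)$, and by symmetry $|\gamma_n-\gamma'_n|=O(\delta^n)$.

Taking $\gamma'=f^*\gamma$ shows that $\gamma_n$ converges at rate $\delta^n$ to a class $\alpha^+\ge0$. This class is independent of $\gamma$ and satisfies $\alpha^+\cdot\om^{k-1}=1$. As $|f^*\alpha|\le|f^*\om|\,|\alpha|$, the ratio $d_{n+1}(\gamma)/d_n(\gamma)=f^*\gamma_n\cdot\om^{k-1}$ converges at the same rate, necessarily to $\lambda$. Hence $L\alpha^+=\alpha^+$ and $\lambda^{-n}d_n(\gamma)=\ell(\gamma)+O(\delta^n)$ with $\ell(\gamma)>0$. Assertion (1) follows by linearity and from $|L^n\alpha|\le|L^n\om|\,|\alpha|$.

In (2), each $\alpha_Y$ is a limit of pushforwards of K\"ahler classes from higher models \cite[\S2]{Bou}. So \eqref{eq:siu} holds for $\alpha$ and any nef and big Cartier class $\beta$. Let $h$ be a K\"ahler class on a model $Y$, and take $\gamma=\om$ and $\beta=\gamma_n+\eps h$. Since $\alpha\le\alpha^+=L^n\alpha^+\le C\gamma_n$, estimate \eqref{eq:mixed} gives
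$$
\alpha\le\frac{\alpha\cdot h^{k-1}+C\eps}{\gamma_n\cdot h^{k-1}}\,(\gamma_n+\eps h).
$$
In the limit, $t\alpha^+_Y-\alpha_Y$ is pseudoeffective for $t=(\alpha\cdot h^{k-1})/(\alpha^+\cdot h^{k-1})$. It has degree zero with respect to $h$, so it vanishes. Pushing forward to $X$ shows that $t$ does not depend on $Y$.
\end{proof}

\subsection{Volume estimates}
Controlling potentials through the Jacobian goes back to \cite{FJ1,G}, and its use on high models appears in \cite{Ne}. What matters in (3) below is that $C$ does not depend on $u$.

\begin{lem}\label{lem:vol}
\begin{enumerate}
\item There is $q<\infty$ such that $\norm[L^1]{Lu}\le C\norm[L^q]{u}$.
\item For $u$ dsh, there is $\eps>0$ such that $\sup_n\int e^{\eps|L^nu|}dV<\infty$.
\item For $u$ dsh, $\limsup_n\norm[L^1]{L^nu}\le C\norm[A]{u}$.
\end{enumerate}
\end{lem}

\begin{proof}
On a desingularized graph of $f$, small negative powers of the Jacobians of both projections are integrable. So (1) follows from H\"older's inequality.

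For (2), write $L^nu=m_n+h_n$ with $m_n$ constant and $\int h_ndV=0$. By Proposition \ref{prop:spec}, $dd^ch_n$ is a difference of positive currents of bounded mass on $X$. Thus $h_n$ is a difference of functions from a compact family of qpsh functions, and the $h_n$ are uniformly exponentially integrable. By (1), $m_{n+1}=\kappa m_n+O(1)$, so $m_n$ is bounded.

For (3), let $t>\norm[A]{u}$. Jensen's inequality and a change of variables give
$$
\int\Big(\frac2t|u|\circ f^n+2\log|Jf^n|\Big)dV\le\log\Big(\lambda_k^n\int e^{2|u|/t}dV\Big).
$$
The right side is $O(n)$ by Lemma \ref{lem:approx}. By (2), the function $-\log|Jf^n|=\sum_{j<n}G_J\circ f^j$ has $L^1$ norm at most $C\lambda^n$.
\end{proof}

\begin{cor}\label{cor:compare}
Every Weil current $S$ satisfies $\limsup_n\norm[*]{L^nS}\le C(|[S]|+\norm[A]{S})$.
\end{cor}

\begin{proof}
Let $t>|[S]|+\norm[A]{S}$ and choose $R\in\cC([S]+t\om)$. Then $S=R-t\om+dd^cu$, and $\norm[A]{u}\le Ct$ by Lemma \ref{lem:min}. The positive currents $L^nR$ and $tL^n\om$ have mass at most $Ct$. Lemma \ref{lem:vol}(3) controls $L^nu$.
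\end{proof}

\section{The invariant current $T^+$}\label{sec:T+}

From now on $T^+$ denotes a Weil current. The current in Theorem \ref{main1} is $T^+_X$.

\subsection{Construction of $T^+$}\label{ss:construct}
The operator $L$ maps $\cC(\alpha^+)$ to itself. Let $S_{\min}\in\cC(\alpha^+)$ be given by Lemma \ref{lem:min}. The next argument adapts that of \cite{Sib,G,Bay} for $1$-stable maps.

\begin{thm}\label{thm:construct}
The sequence $L^nS_{\min}$ converges to a current $T^+\in\cC(\alpha^+)$ with $LT^+=T^+$. Any $L$-invariant $S\in\cC(\alpha^+)$ equals $T^++dd^cw$ with $w\le0$.
\end{thm}

\begin{proof}
We have $LS_{\min}=S_{\min}+dd^c\gamma$ with $\gamma\le0$. Hence $L^nS_{\min}=S_{\min}+dd^cg_n$, where $g_n=\sum_{j<n}L^j\gamma$ is decreasing. Let $m_n=\int g_ndV$. By compactness of $\cC(\alpha^+)$, the functions $g_n-m_n$ are bounded in $L^q$. So the relation $g_{n+1}=\gamma+Lg_n$ gives $m_{n+1}=\kappa m_n+O(1)$. Therefore $m_n$ is bounded and $g_n$ converges in $L^1$ to some $g$. The limit $T^+=S_{\min}+dd^cg$ is invariant by continuity of $L$.

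If $S=S_{\min}+dd^cu$ is invariant, then $u$ is bounded above. Since $\kappa\neq1$, we can add a constant to $u$ so that $u=\gamma+Lu$. Then $u=g_n+L^nu\le g_n+\kappa^n\sup u$, and so $u\le g$.
\end{proof}

\subsection{Pullbacks of K\"ahler forms}\label{ss:conv}

\begin{thm}\label{thm:conv}
If $S$ is a diffuse positive Weil current with Cartier class, then $L^nS\to\ell(S)T^+$.
\end{thm}

\begin{proof}
If $\ell(S)=0$ the masses tend to zero, so we may assume $\ell(S)=1$. Let $D$ be the divisorial part of $S_{\min}$.

\emph{Suppose that $D=0$.} For fixed $m$ the current $L^mS-S_{\min}$ is diffuse. By Corollary \ref{cor:compare},
$$
\limsup_{n\to\infty}\norm[*]{L^{n+m}S-L^nS_{\min}}\le C\,|L^m[S]-\alpha^+|.
$$
The right side tends to $0$ as $m\to\infty$, and $L^nS_{\min}\to T^+$. Hence $L^nS\to T^+$.

\emph{Suppose that $D\ne0$.} Let $\Omega$ be the set of elements of $\cC(\alpha^+)$ having an infinite backward $L$-orbit in $\cC(\alpha^+)$. It contains $T^+$. By diagonal extraction, it also contains every cluster value of $L^nS$. So it suffices to show that $\Omega$ is a single point.

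Every element of $\cC(\alpha^+)$ dominates $D$. In particular the divisorial part $LD$ of $LS_{\min}$ does. The sequence $L^nD\le L^nS_{\min}$ therefore increases to an invariant current $D_\infty\ne0$, which is dominated by every element of $\Omega$. The class $\alpha^+-[D_\infty]$ is invariant, and it is the limit of the classes of the diffuse positive currents $L^n(S_{\min}-D)$. By Proposition \ref{prop:spec}(2), $[D_\infty]=c\alpha^+$ with $0<c\le1$.

If $c=1$, then $\Omega=\{D_\infty\}$. If $c<1$, the map $R\mapsto(R-D_\infty)/(1-c)$ commutes with $L$ and sends $\Omega$ into $\cC(\alpha^+)$, hence into $\Omega$. It is a dilation of ratio $(1-c)^{-1}>1$ centered at $D_\infty/c$. As $\Omega$ is bounded, $\Omega=\{D_\infty/c\}$.
\end{proof}

By linearity $L^n\beta\to\ell(\beta)T^+$ for every smooth closed form $\beta$. A diffuse positive current $R$ satisfies $R_Y\le\pi^*R_X$, so in the limit $T^+_Y\le\pi^*T^+_X$. The difference is an effective exceptional divisor. Applying $f^*$, we see that on $X$ the current $f^*T^+_X-\lambda T^+_X$ is an effective divisor carried by contracted hypersurfaces. If $f$ is $1$-stable, then $\alpha^+_X$ is an eigenvector of $f^*$ on $H^{1,1}(X)$ for the eigenvalue $\lambda$. This divisor then has class zero, and so it vanishes.

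\subsection{Pullbacks of singular currents}
Let $\cV\subset\R^{\Div}\times\R$ be the closure, in the product topology, of the set of pairs $(t\ord_E,a)$ with $t\ge0$ and $a\ge tA(E)$. For $\xi=(v,a)\in\cV$, the form $v$ is linear, is non-negative on effective divisors, and satisfies $|v(P)|\le a\norm[A]{P}$. In particular $B=\{a\le1\}$ is compact. Divisors in $\Div$ with rational coefficients are stable under coefficientwise $\max$ and $\min$, as one sees by blowing up sums of ideals, and each $v$ commutes with these operations. By \eqref{eq:jac},
$$
\Phi(v,a)=\big(v\circ L,\ \lambda^{-1}(a+v(J))\big)
$$
defines a continuous homogeneous self-map of $\cV$. For effective $P$, Lemma \ref{lem:min} gives $v(L^nP)\le Ca\,|[L^nP]|$. It follows that
\begin{equation}\label{eq:bounded}
a(\Phi^n\xi)=\lambda^{-n}a+\sum_{j<n}\lambda^{j-n}v(L^jJ)\le Ca .
\end{equation}
So $\cK=\bigcap_m\overline{\bigcup_{n\ge m}\Phi^nB}$ is compact, $\Phi\cK=\cK$, and every neighborhood of $\cK$ contains $\Phi^nB$ for large $n$. By Proposition \ref{prop:spec},
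\begin{equation}\label{eq:dom}
v(P)\le C\ell(P)\qquad\text{for all }(v,a)\in\cK\text{ and }P\ge0.
\end{equation}

\begin{prop}\label{prop:finite}
The set $\cK\setminus\{0\}$ consists of periodic points, and it lies on finitely many rays, generated by points $\xi_i=(v_i,a_i)$, $1\le i\le r$. There are effective $P_i\in\Div$ with $v_j(P_i)=\delta_{ij}$.
\end{prop}

\begin{proof}
Let $w_1,\dots,w_s$ be non-zero, pairwise non-proportional first components of points of $\cV$, and let $Q$ be a rational effective divisor. Choose rational divisors $Q_{ij}=-Q_{ji}$ with $w_i(Q_{ij})>0$ for $i\neq j$. For a large integer $M$, set $Q_i=\min(Q,M\min_{j\ne i}\max(Q_{ij},0))$. No prime divisor appears in two of the $Q_i$, so
\begin{equation}\label{eq:sep}
Q_i\ge0,\qquad\sum Q_i\le Q,\qquad w_i(Q_i)=w_i(Q).
\end{equation}
Take $Q=\max(J,0)$ and suppose that the $w_i$ come from $\cK$ and satisfy $w_i(J)\ge c>0$. Then \eqref{eq:dom} gives $sc\le C\ell(Q)$. Thus for each $c>0$, \emph{the $v$ that occur in $\cK$ with $v(J)\ge c$ lie on finitely many rays.}

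Let $\xi_0\in\cK\setminus\{0\}$, and choose a backward orbit $\xi_{-n}=(v_{-n},a_{-n})$ in $\cK$. By \eqref{eq:bounded}, $a_{-n}\ge a_0/C$ and
\begin{equation}\label{eq:series}
a_{-n}=\sum_{j\ge1}\lambda^{-j}v_{-n-j}(J).
\end{equation}
So there is $c>0$ such that $c\le v_{-n}(J)\le C$ for infinitely many $n$. Infinitely many of these $v_{-n}$ lie on one ray. This ray is periodic under $v\mapsto v\circ L$, and the two-sided bound forces its multiplier to be $1$. Hence the sequence $(v_{-n})$ is periodic, and by \eqref{eq:series} so is $(\xi_{-n})$.

On a periodic orbit, \eqref{eq:series} shows that $v$ determines $a$. Rescale a non-zero cycle so that the maximum of $a$ on it is $1$. It then lies in $\cK$, and the point preceding the maximum has $v(J)\ge\lambda-1$. So there are finitely many cycles up to scale. The last assertion follows from \eqref{eq:sep}, applied to the $v_i$ and to a $Q$ on which they are all positive.
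\end{proof}

For $u$ dsh, put $v_i(u)=\lim v_i(P_m)$, with $P_m$ as in Lemma \ref{lem:approx}. This is linear in $u$, and $v_i(G_P)=-v_i(P)$. It is non-negative if all $\ord_Eu$ are. We claim that
\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}\norm[A]{L^nu}\le C\max_i|v_i(u)|,
\end{equation}
where the right side is $0$ if $r=0$. For $u=G_P$ the left side is at most $\sup_\cK|v(P)|$, and the claim follows from Proposition \ref{prop:finite}. It extends to all $u$ by density, because $\norm[A]{L^nu}\le C\norm[A]{u}$ by \eqref{eq:jac} and \eqref{eq:bounded}.

A non-zero coherent ideal $\cI$ defines an element of $\Div$. Products of ideals correspond to sums of divisors, and sums of ideals to minima. So among the proper analytic subsets $Z\subset X$ with $v_i(\cI_Z)>0$ there is a smallest one, and it is irreducible. We call it the \emph{center} $Z_i$ of $v_i$. Then $v_i(\cI)>0$ if and only if $\cI$ vanishes on $Z_i$. Centers on other models are defined in the same way.

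\begin{proof}[End of the proof of Theorem \ref{main1}]
Write $S=\beta+dd^cu$ with $\beta$ smooth. Each $Z_i$ contains a point where $u$ has zero Lelong number, and by Skoda's theorem $\cJ(mu)$ is trivial there. Thus $v_i(u)=0$ for all $i$, and $\norm[A]{L^mu}\to0$ by \eqref{eq:limsup}. Lemma \ref{lem:vol}(3), applied to $L^mu$, shows that $L^nu\to0$ in $L^1$. Since $L^n\beta\to\ell(S)T^+$, we are done.
\end{proof}

\section{Finer properties of $T^+$ on surfaces}\label{sec:surf}

In this section $k=2$. Replacing $f$ by an iterate replaces $\Phi$ by the same iterate, and changes neither $T^+$ nor the rays $\R_+\xi_i$. Until \S\ref{ss:lelong} we may therefore assume that $\Phi\xi_i=\xi_i$ for all $i$.

If $X$ is not projective, then $r=0$. Indeed, $H^{2,0}(X)\neq0$, so it contains an eigenvector of $f^*$. If $Z\geq0$ is the divisor of this form, then $J=Z-f^*Z$, and \eqref{eq:bounded} gives $a(\Phi^n\xi)\le\lambda^{-n}(a+v(Z))$. If $X$ is projective, each $v$ is a limit of divisorial valuations, and hence is itself a real valuation of $\C(X)$.

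\subsection{Contraction near the fixed rays}
We call \emph{linear} the functions $ta+v(P)$ on $\cV$. A \emph{PL function} is obtained from finitely many of these by linear combinations and maxima. All neighborhoods below are open cones in $\cV\setminus\{0\}$. The next lemma is in the spirit of the local theory of \cite{FJ2,GR}.

\begin{lem}\label{lem:local}
For each $i$ there are $\sigma<1$ and a PL function $N_i\ge0$ with $N_i(\xi_i)=0$, such that $N_i\circ\Phi\le\sigma N_i$ near $\xi_i$. Every linear $\psi$ vanishing at $\xi_i$ satisfies $|\psi|\le C_\psi N_i$ in some neighborhood of $\xi_i$.
\end{lem}

\begin{proof}
\emph{Case 1: the center of $v_i$ on every model is a point.} Let $\Gamma$ be the value group of $v_i$. Suppose that $P$ is integral and $v_i(P)=0$. On a model carrying $\max(P,-P)$, the center $x$ of $v_i$ lies outside the support of this divisor. So $v(P)=0$ on the neighborhood $\{v(\cI_x)>0\}$ of $\xi_i$. Consequently the space of germs of linear functions at $\xi_i$ is a quotient of $\R a\oplus(\Gamma\otimes_\Z\R)$.

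Composition with $\lambda\Phi$ acts on this sum. It sends $a$ to $a+v(J)$, and on the second summand it is induced by multiplication by $\lambda$ on $\Gamma$. By Abhyankar's inequality, either $\Gamma$ has rational rank one or $\Gamma\simeq\Z^2$. In the second case the eigenvalues on $\Gamma\otimes\R$ are $\lambda$ and a real number $\lambda'$ with $|\lambda\lambda'|=[\Gamma:\lambda\Gamma]$. This index is the ramification index of $v_i$ over $f^*\C(X)$, so it is at most $\lambda_2$ \cite[Chapter VI]{ZS}. Thus $|\lambda'|<\lambda$.

Evaluation at $\xi_i$ is an eigenform for the eigenvalue $\lambda$. On its kernel, the eigenvalues of composition with $\Phi$ are therefore $1/\lambda$ and possibly $\lambda'/\lambda$. Choose a triangular basis $\psi_1,\psi_2$ of this kernel, with $\psi_2=0$ in rank one. Then $N_i=|\psi_1|+\eps|\psi_2|$ works for small $\eps$.

\emph{Case 2: the center on some model $Y$ is a curve $E$.} We may assume that $E$ is smooth and $v_i=\ord_E$. By \eqref{eq:jac}, $f$ maps $E$ to itself with ramification index $\lambda$, and $a_i=A(E)$. The degree $d$ of $f|_E$ satisfies $d\lambda\le\lambda_2$, so $d<\lambda$. Put
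$$
N_i=a-v(K_{Y/X}+E).
$$
Let $\pi:Y'\to Y$ be a higher model and $E'$ the strict transform of $E$. Since $E$ is smooth, $K_{Y'/Y}+E'-\pi^*E\ge0$. If $E'+F$ is reduced with simple normal crossings, then $\norm[A]{K_{Y'/X}+E'+F}\le1$. Together these give $0\le v(F)\le N_i$.

Now let $P$ be a divisor on $Y'$ with $\ord_{E'}P=0$, whose support has simple normal crossings with $E'$. On the neighborhood $\{v(E')>0\}$, at most one component $F$ of $P$ has $v(F)>0$, and this component meets $E'$. There $v(P)$ equals $0$ or $\ord_F(P)\,v(F)$. Any linear $\psi$ vanishing at $\xi_i$ has the form $tN_i+v(P)$ for such a $P$, so $|\psi|\le C_\psi N_i$ near $\xi_i$.

Finally, choose $Y'$ so that $f$ lifts to a holomorphic map $g:Y'\to Y$. Let $R_g$ be its ramification divisor. We can arrange that $E'$, $R_g$ and $g^*E$ together have simple normal crossings. Put $P=R_g+E'-g^*E$. Since $J=R_g+g^*K_{Y/X}-K_{Y'/X}$,
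$$
\lambda N_i\circ\Phi-N_i=v(P)-v(K_{Y'/Y}+E'-\pi^*E)\le v(P).
$$
In coordinates with $E=\{y=0\}$, the residue of $g^*(dx\wedge dy/y)$ along $E'$ is $\lambda\,(g|_{E'})^*dx$. Hence $\ord_{E'}P=0$, and $P|_{E'}$ is the ramification divisor of $g|_{E'}$. The components of $P$ that meet $E'$ thus have coefficient at most $d-1$. We conclude that $\lambda N_i\circ\Phi\le dN_i$ near $\xi_i$.
\end{proof}

\begin{lem}\label{lem:global}
There is a PL function $N\ge0$, vanishing at every $\xi_i$, such that $N\circ\Phi^n\le N/2$ for all large $n$. If $\psi$ is linear and vanishes at every $\xi_i$, then $|\psi\circ\Phi^m|\le CN$ on $\cV$ for some $m$ and $C$.
\end{lem}

\begin{proof}
If $r=0$, take $N=a$. Otherwise we use the following consequence of Proposition \ref{prop:finite}.
\begin{itemize}
\item[$(*)$] Given neighborhoods of all the $\xi_j$, their union contains $\Phi^nB\cap\{a\ge1/2\}$ for all large $n$.
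\end{itemize}
Choose disjoint neighborhoods $O_i$ of the $\xi_i$, and smaller ones $U_i$ with $\Phi U_i\subset O_i$, on which $N_i\circ\Phi\le\sigma N_i$ and $|a\circ\Phi-a|\le CN_i$. Let $n_0$ be given by $(*)$ for the $U_i$. Choose neighborhoods $W_i$ so small that $\Phi^nW_i\subset U_i$ for $0\le n\le n_0$, and that $N_i\le\min(1,\frac{1-\sigma}{2C})\,a$ on $W_i$.

Let $\xi\in W_i$ with $a(\xi)=1$, and suppose that $\xi,\dots,\Phi^{n-1}\xi\in U_i$. Then $\Phi^n\xi\in O_i$ and $|a(\Phi^n\xi)-1|\le1/2$, so $\Phi^n\xi\in U_i$ by $(*)$ or by the choice of $W_i$. By induction the whole orbit stays in $U_i$. Hence $N_i\circ\Phi^n\le\sigma^nN_i$ on $W_i$. Using $(*)$ again, any given neighborhood of $\xi_i$ contains $\Phi^nW_i$ for large $n$.

The set $W_i$ contains a set $\{\max_s|\psi_s|<a\}$, for finitely many linear $\psi_s$ vanishing at $\xi_i$. So $M_i=\max(0,2\max_s|\psi_s|-a)$ vanishes near $\xi_i$ and is at least $a$ outside $W_i$. Put $N=\min_i(N_i+M_i)$. Then $N\le N_i$ near $\xi_i$, while $N\ge N_i$ on $W_i$ and $N\ge a$ outside $\bigcup W_i$.

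Let $n$ be large. On $W_i$ we get $N\circ\Phi^n\le\sigma^nN_i\le N/2$. Outside $\bigcup W_i$ we get $N\circ\Phi^n\le a/2\le N/2$, because $N$ vanishes on $\cK$. The bound on $\psi\circ\Phi^m$ follows from Lemma \ref{lem:local} on each $W_i$, and from \eqref{eq:bounded} elsewhere.
\end{proof}

Passing to a further iterate, we assume that $N\circ\Phi\le N/2$ and $\lambda>2$.

\subsection{From valuations to orbits}
Write a PL function as $\Psi=\psi(a,v(Q_1),\dots,v(Q_s))$, with $\psi$ homogeneous and Lipschitz. For $x\in X$ and $a\in\R$, set $\Psi(x,a)=\psi(a,G_{Q_1}(x),\dots,G_{Q_s}(x))$. Let $b\ge0$, and let $\mu$ be a probability measure with $\mu\le e^{2b}dV$. We put
$$
\Psi_n(x)=\Psi\big(f^n(x),\,b-\log|Jf^n(x)|\big).
$$
With $G_Q\circ f$ as Green function of $f^*Q$, the chain rule gives $(\Psi\circ\Phi)_n=\lambda^{-1}\Psi_{n+1}$.

\begin{lem}\label{lem:transfer}
If $\Psi\ge0$ on $\cV$, then $\int\max(-\Psi_n,0)\,d\mu\le C(n+\log(2+b))$, with $C$ independent of $n$, $b$ and $\mu$.
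\end{lem}

\begin{proof}
Choose a model $Y$ and a reduced simple normal crossing divisor $\Delta=\sum E_j$ on it, supporting $K_{Y/X}$ and all the $Q_l$. Put $A_Y=K_{Y/X}+\Delta$ and take $G_\Delta\ge0$. For $x\in Y\setminus\Delta$ there is a monomial valuation $v_x$ on $(Y,\Delta)$, possibly trivial, with $v_x(E_j)=G_{E_j}(x)+O(1)$ for all $j$. Its weights are the $G_{E_j}(x)$ for the components passing close to $x$. A monomial valuation $v$ with rational weights is divisorial, with log discrepancy $v(A_Y)$. By continuity, $(v_x,a')\in\cV$ whenever $a'\ge v_x(A_Y)$. Since $\psi$ is Lipschitz, for all $a\in\R$ we get
$$
\Psi(x,a)\ge-C-C\max(G_{A_Y}(x)-a,0).
$$
Consider
$$
y=2\big(G_{A_Y}\circ f^n+\log|Jf^n|-b\big)-3\log(1+G_\Delta\circ f^n).
$$
A change of variables gives $\int e^yd\mu\le\lambda_2^n\int e^{2G_{A_Y}}(1+G_\Delta)^{-3}dV$. The last integral is finite, because on $Y$ the form $e^{2G_{A_Y}}dV$ has at worst the singularities $|z_1z_2|^{-2}$. By Jensen's inequality, $\int\max(y,0)\,d\mu\le C(n+1)$. Lemma \ref{lem:vol}(2) and Jensen's inequality also give $\int G_\Delta\circ f^nd\mu\le C\lambda^n(1+b)$. So $\int\log(1+G_\Delta\circ f^n)d\mu\le C(n+\log(2+b))$, and the lemma follows.
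\end{proof}

We write $N$ as $|N|$, so that $N(x,a)\ge0$. Applying Lemma \ref{lem:transfer} to $N/2-N\circ\Phi$ and iterating, we obtain $\int N_nd\mu\le C(\lambda/2)^n(\int N_0d\mu+\log(2+b))$. Here $N_n$ denotes $\Psi_n$ for $\Psi=N$. Now let $Q\in\Div$ be killed by all the $v_i$. Lemma \ref{lem:global} and a second application of Lemma \ref{lem:transfer} give $m$ and $C$ such that
\begin{equation}\label{eq:decay}
\int|L^nG_Q|\,d\mu\le C2^{-n}\Big(\int N(x,b)\,d\mu(x)+\log(2+b)\Big)\qquad(n\ge m).
\end{equation}

\begin{prop}\label{prop:escape}
There are $L$-invariant functions $H_1,\dots,H_r\geq0$ in $L^1(X)$, none of them zero, such that
$$
\norm[L^1]{L^nG_P-\textstyle\sum v_i(P)H_i}=O(2^{-n})\quad\text{for all }P\in\Div.
$$
For every dsh function $u$, we have $L^nu\to-\sum v_i(u)H_i$ in $L^1$.
\end{prop}

\begin{proof}
Let $P_i$ be as in Proposition \ref{prop:finite}. The divisor $Q=LP_i-P_i$ is killed by every $v_j$. By \eqref{eq:decay} with $\mu=dV$ and $b=0$, the sequence $L^nG_{P_i}$ converges at rate $2^{-n}$, in $L^1$ and almost everywhere, to an invariant function $H_i\ge0$. Applying \eqref{eq:decay} to $P-\sum v_i(P)P_i$ gives the first estimate. The statement for dsh functions follows by Lemmas \ref{lem:approx} and \ref{lem:vol}(3).

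It remains to see that $H_i\ne0$. Take $m$ as in \eqref{eq:decay} for $Q=LP_i-P_i$. Take $(Y,\Delta)$ as in the previous proof, supporting $L^mP_i$ and the divisors that appear in $N$. For a large fixed $M$ and $t\to\infty$, let
$$
\Omega_t=\{x:|G_{E_j}(x)-tv_i(E_j)|\le M\text{ for all }j\}.
$$
The components with $v_i(E_j)>0$ have a common point. A computation in coordinates at a general such point shows that $\Omega_t$ has volume at least $ce^{-2tv_i(A_Y)}\ge ce^{-2ta_i}$. Let $\mu$ be the normalized volume on $\Omega_t$, so that we can take $b=ta_i+O(1)$. On $\Omega_t$ we have $N(x,b)=N(t\xi_i)+O(1)=O(1)$ and $L^mG_{P_i}=t+O(1)$. Summing \eqref{eq:decay} over $n\ge m$ gives $\int H_i\,d\mu\ge t-C\log t$, which is positive for large $t$.
\end{proof}

A non-zero invariant function is not constant. By compactness of the simplex, there is therefore $c>0$ with
\begin{equation}\label{eq:indep}
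\norm[*]{dd^c\textstyle\sum t_iH_i}\ge c\sum t_i\qquad\text{whenever all }t_i\ge0.
\end{equation}

\subsection{Lelong numbers and speed of convergence}\label{ss:lelong}
Let $f^p$ be the iterate to which we have passed. In this subsection $L$ still refers to $f^p$.

\begin{proof}[Proof of Theorem \ref{main2}(1)]
Write $S=\beta+dd^cu$ with $\beta$ smooth. By Proposition \ref{prop:escape},
$$
L^nS\to\ell(S)T^+-\sum v_i(u)\,dd^cH_i,
$$
and every $v_i(u)$ is non-negative. Suppose that $S$ has generic Lelong number $\nu>0$ along the point or curve $Z_i$. Then $\ord_Eu\ge\nu\ord_E\cI_{Z_i}$ for all $E$, so $v_i(u)>0$. By \eqref{eq:indep} the limit differs from $\ell(S)T^+$. Being cohomologous to $\ell(S)T^+$, it is not a multiple of $T^+$. The converse is Theorem \ref{main1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(2)]
The limit is known from Theorem \ref{main1}, so only the rate is at issue. We prove that $L^nS$ converges exponentially fast whenever $S$ is a smooth closed form or a divisor on some model. Applying this to $f^{j*}S$ for $0\le j<p$ gives the result.

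For a Weil class $\alpha$, let $\Theta(\alpha)$ be the Weil current of class $\alpha$ that equals the harmonic form of $\alpha_X$ on $X$. Define $\rho(\alpha)$ by
$$
L\Theta(\alpha)-\Theta(L\alpha)=dd^c\rho(\alpha),\qquad\int\rho(\alpha)\,dV=0.
$$
On $X$, the left side depends linearly on $\alpha_Y$ for one fixed model $Y$. Pulled back to the graph of $f^p$, it is a smooth form plus a divisor. So $\rho$ takes values in a finite dimensional space of Green functions. Similarly $S=\Theta([S])+dd^cu_0$, where $u_0$ is a Green function. Setting $\alpha_n=L^n[S]$, we find by induction that
$$
L^nS=\Theta(\alpha_n)+dd^c\Big(L^nu_0+\sum_{j<n}L^j\rho(\alpha_{n-1-j})\Big).
$$
Let $\Pi u=\lim L^nu$ and $\rho_\infty=\ell(S)\rho(\alpha^+)$. On a finite dimensional space of Green functions, $L^j-\Pi=O(2^{-j})$. Also $\rho(\alpha_j)-\rho_\infty=O(\delta^j)$. Up to an exponentially small error in $L^1$, the sum above therefore equals
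$$
n\,\Pi\rho_\infty+\sum_{j\ge0}(L^j-\Pi)\rho_\infty+\sum_{j\ge0}\Pi\big(\rho(\alpha_j)-\rho_\infty\big).
$$
Since $L^nS$ is bounded, $dd^c\Pi\rho_\infty=0$. The terms $\Theta(\alpha_n)_X$ and $L^nu_0$ converge exponentially fast as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(3)]
Let $D$ be the divisorial part of $T^+$, so that $LD=D$. Put $\om'=\om/\ell(\om)$. Given $\eps>0$, choose $m$ with $|[L^m\om']-\alpha^+|<\eps$, and choose $R\in\cC([L^m\om']+\eps\om-\alpha^+)$. Then
$$
T^++R=L^m\om'+\eps\om+dd^cu,
$$
with $\ord_Eu\ge\ord_ED\ge0$ for all $E$. Apply $L^n$ and let $n\to\infty$. Since $|[R]|\le2\eps$, we get $\norm[*]{dd^c\sum v_i(u)H_i}\le C\eps$. So $0\le v_i(u)\le C\eps$ by \eqref{eq:indep}. Now $\norm[A]{D}=\norm[A]{L^nD}\le\norm[A]{L^nu}$ for all $n$, and \eqref{eq:limsup} gives $\norm[A]{D}\le C\eps$. As $C$ does not depend on $\eps$, we conclude that $D=0$.
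\end{proof}

\subsection{Laminarity of $T^+$}\label{ss:lam}
We return to the original map $f$. We use the criteria of Dujardin \cite{Du} and Dinh \cite{Di}, in the form given in \cite[\S\S2.4 and 3.3]{DDG}, where the definitions can also be found. Let $C_n$ be irreducible curves in a projective surface, of degrees $d_n\to\infty$, with $C_n/d_n\to T$. If their geometric genus is $O(d_n)$, then $T$ is a strongly approximable woven current. If in addition the total number of local branches at singular points is $O(d_n)$, then $T$ is a strongly approximable laminar current.

\begin{proof}[Proof of Theorem \ref{main2}(4)]
Choose models $\pi_n:Y_n\to X$, with $Y_0=X$, such that $f$ lifts to holomorphic maps $g_n:Y_n\to Y_{n-1}$. Let $\hat C_0$ be a very general hyperplane section, and put $\hat C_n=g_n^*\hat C_{n-1}$ and $C_n=\pi_{n*}\hat C_n$. By Bertini's theorem $\hat C_n$ is smooth and irreducible. By Theorem \ref{main1}, $\lambda^{-n}C_n$ converges to a positive multiple of $T^+_X$.

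Let $k_n=K_{Y_n}\cdot\hat C_n$. The genus $\gamma_n$ of $\hat C_n$ satisfies $2\gamma_n-2=k_n+\lambda_2^n\hat C_0^2$. The number of branches at singular points of $C_n$ is at most $K_{Y_n/X}\cdot\hat C_n=k_n-K_X\cdot C_n$. So it suffices to show that $k_n\le C\lambda^n$.

Fix a curve $\Sigma\subset X$ outside of which the graph of $f$ is an unramified cover of the target. Any curve of $Y_{n-1}$ over which $g_n$ ramifies lies above $\Sigma$. Hence $g_{n*}R_{g_n}\le\lambda_2\pi_{n-1}^*\Sigma$. Since $\hat C_{n-1}$ is nef,
$$
k_n=\lambda_2k_{n-1}+g_{n*}R_{g_n}\cdot\hat C_{n-1}\le\lambda_2k_{n-1}+\lambda_2\,\Sigma\cdot C_{n-1}\le\lambda_2k_{n-1}+C\lambda^n.
$$
As $\lambda_2<\lambda$, this gives $k_n\le C\lambda^n$.
\end{proof}

\section{The invariant current $T^-$}\label{sec:T-}

Here $k=2$ and $\lambda_2<\lambda$. For a Weil current or class $S$, put $(f_*S)_Y=g_*S_{Y'}$, where $g:Y'\to Y$ is a holomorphic lift of $f$. For a function, put $f_*u(y)=\sum_{f(x)=y}u(x)$. The operator $f_*$ is functorial and commutes with $dd^c$. It preserves positivity and divisorial parts, and it is continuous on positive currents. We now let $L=\lambda^{-1}f_*$, which multiplies constants by $\kappa=\lambda_2/\lambda<1$.

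\subsection{Convergence towards $T^-$}
Apart from these formal properties, Corollary \ref{cor:compare} and \S\S\ref{ss:construct}--\ref{ss:conv} use only Proposition \ref{prop:spec} and Lemma \ref{lem:vol}. We check both for the new operator.

By \cite[Theorem 3.5 and Corollary 3.6]{BFJ}, $f_*$ acts on the Hilbert completion $\mathrm L^2$ of the Cartier classes for the intersection form, and this space contains all nef Weil classes. There is a non-zero nef class $\alpha^-=L\alpha^-$ such that, for each $\alpha\in\mathrm L^2$, the sequence $L^n\alpha$ converges exponentially fast in $\mathrm L^2$ to $(\alpha\cdot\alpha^+)\alpha^-$. If $t>C\norm[\mathrm L^2]{\alpha}$, then the classes $t\om\pm\alpha$ have positive degree and positive square on every model, so they are pseudoeffective. Thus $|\alpha|\le C\norm[\mathrm L^2]{\alpha}$, which gives Proposition \ref{prop:spec}(1). Part (2) holds because the class of a diffuse positive current on a surface is nef.

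The proofs of Lemma \ref{lem:vol}(1) and (2) are unchanged. For (3), let $t>\norm[A]{u}$. Jensen's inequality for the probability measure $\lambda_2^{-n}|Jf^n|^2dV$ gives
$$
\int f^n_*|u|\,dV\le t\int f^n_*\log|Jf^n|\,dV+\frac t2\,\lambda_2^n\log\int e^{2|u|/t}dV.
$$
By (2), the function $f^n_*\log|Jf^n|=-\sum_{j<n}\lambda_2^j\,f_*^{n-j}G_J$ has $L^1$ norm at most $C\lambda^n$. This proves (3).

Theorems \ref{thm:construct} and \ref{thm:conv} therefore hold for $f_*$. They produce an invariant current $T^-\in\cC(\alpha^-)$, with minimal singularities among the invariant currents in its class, such that $L^nS\to(S\cdot\alpha^+)T^-$ for every diffuse positive $S$ with Cartier class. A positive current on $X$ without Lelong numbers is diffuse. The statement about $f_*T^-_X-\lambda T^-_X$ follows as at the end of \S\ref{ss:conv}.

\subsection{Wovenness of $T^-$}
Let $X$ be projective. Write each hyperplane section as $H=\om_{FS}+dd^cu_H$, where $u_H\le0$ and the average of $u_H$ over $H$ is a constant function. The average of $\norm[L^1]{L^nu_H}$ is then $C\kappa^n$, which is summable. So $L^nH$ converges to a positive multiple of $T^-$ for almost every $H$. A very general $H$ avoids the indeterminacy points of every $f^n$, and $f^n|_H$ is birational onto its image \cite[\S3.3]{DDG}. Thus $f^n_*H$ is an irreducible curve of constant geometric genus. The criterion in \S\ref{ss:lam} completes the proof of Theorem \ref{main3}.

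\section{Examples}\label{sec:ex}

\begin{eg}
Let $X=(\C/\Z[i])^2$ and $f(z,w)=((2+i)z,(2-i)w)$. Then $\lambda_1=5$ and $\lambda_2=25=\lambda_1^2$. The operator $\lambda_1^{-1}f^*$ multiplies $dz\wedge d\bar w$ by $(3+4i)/5$, which has modulus one and is not a root of unity. If $\om$ is a flat K\"ahler form with a non-zero $dz\wedge d\bar w$ term, then $\lambda_1^{-pn}f^{pn*}\om$ diverges for every $p\geq1$. So Theorem \ref{main1} cannot be extended to $\lambda_2=\lambda_1^2$.
\end{eg}

\begin{eg}
On $\cp^1\times\cp^1$, let $f(z,w)=(z^2,R(w))$, where $R$ is an irrational rotation. Then $\lambda_1=\lambda_2=2$. For a product K\"ahler form $\om=\om_1(z)+\om_2(w)$, the difference $2^{-n}f^n_*\om-R^n_*\om_2$ tends to zero. If $\om_2$ is not rotation invariant, there is no convergence along any arithmetic progression. So Theorem \ref{main3} cannot be extended to $\lambda_2=\lambda_1$.
\end{eg}

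\begin{eg}
On $\cp^1\times\cp^1$, let $f(z,w)=(z^{-3},w^2)$, so that $\lambda_1=3$ and $\lambda_2=6$. The operator $\lambda_1^{-1}f^*$ exchanges the curves $\{z=0\}$ and $\{z=\infty\}$. This shows that the subvarieties $Z_i$ in Theorem \ref{main1} and the period $p$ in Theorem \ref{main2} are both needed.
\end{eg}

\begin{thebibliography}{DDG}
\bibitem[Bay]{Bay} T. Bayraktar, \emph{Green currents for meromorphic maps of compact K\"ahler manifolds}, J. Geom. Anal. 23 (2013).
\bibitem[BDJ]{BDJ} J. Bell, J. Diller, M. Jonsson, \emph{A transcendental dynamical degree}, Acta Math. 225 (2020).
\bibitem[Bou]{Bou} S. Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004).
\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. 141 (2008).
\bibitem[DaF]{DaF} N.-B. Dang, C. Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. 194 (2021).
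\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.
\bibitem[DDG]{DDG} J. Diller, R. Dujardin, V. Guedj, \emph{Dynamics of meromorphic maps with small topological degree I: from cohomology to currents}, Indiana Univ. Math. J. 59 (2010); arXiv:0803.0955.
\bibitem[DR]{DR} J. Diller, R. Roeder, \emph{Equidistribution without stability for toric surface maps}, arXiv:2304.00992.
\bibitem[Di]{Di} T.-C. Dinh, \emph{Suites d'applications m\'eromorphes multivalu\'ees et courants laminaires}, J. Geom. Anal. 15 (2005).
\bibitem[DS1]{DS1} T.-C. Dinh, N. Sibony, \emph{Regularization of currents and entropy}, Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004).
\bibitem[DS2]{DS2} T.-C. Dinh, N. Sibony, \emph{Equidistribution towards the Green current for holomorphic maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem[Du]{Du} R. Dujardin, \emph{Laminar currents in $\cp^2$}, Math. Ann. 325 (2003).
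\bibitem[Fav]{Fav} C. Favre, \emph{Les applications monomiales en deux dimensions}, Michigan Math. J. 51 (2003).
\bibitem[FJ1]{FJ1} C. Favre, M. Jonsson, \emph{Brolin's theorem for curves in two complex dimensions}, Ann. Inst. Fourier 53 (2003).
\bibitem[FJ2]{FJ2} C. Favre, M. Jonsson, \emph{Eigenvaluations}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem[GR]{GR} W. Gignac, M. Ruggiero, \emph{Growth of attraction rates for iterates of a superattracting germ}, Indiana Univ. Math. J. 63 (2014).
\bibitem[G]{G} V. Guedj, \emph{Decay of volumes under iteration of meromorphic mappings}, Ann. Inst. Fourier 54 (2004).
\bibitem[Hi]{Hi} H. Hironaka, \emph{Flattening theorem in complex-analytic geometry}, Amer. J. Math. 97 (1975).
\bibitem[Hu]{Hu} F. Hu, \emph{Degree growth of rational and meromorphic self-maps}, arXiv:2610.18094.
\bibitem[Ne]{Ne} A. Nerri\`ere, \emph{Random products of birational maps: equidistribution of preimages of curves}, arXiv:2605.19803.
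\bibitem[Po]{Po} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016).
\bibitem[Sib]{Sib} N. Sibony, \emph{Dynamique des applications rationnelles de $\cp^k$}, Panor. Synth\`eses 8, Soc. Math. France, 1999.
\bibitem[Xie]{Xie} J. Xie, \emph{Algebraic dynamics and recursive inequalities}, arXiv:2402.12678.
\bibitem[ZS]{ZS} O. Zariski, P. Samuel, \emph{Commutative algebra, Vol. II}, Van Nostrand, 1960.
\end{thebibliography}

\end{document}
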